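\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,theorem}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{pf}[1][Proof]{\noindent\emph{\textbf{#1}}\\ $\lhd$~}{~$\rhd$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ent}{\mathbf{Ent}_\mu}
\newcommand{\Var}{\mathbf{Var}_\mu}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tO}{\widetilde{\mathcal O}}
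\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\sl A geometric characterization of the logarithmic Sobolev\\ inequality on loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the compact simply connected Riemannian manifolds whose Brownian loop measure satisfies a logarithmic Sobolev inequality. The necessary and sufficient condition is positivity of curvature on average along geodesics. When the holonomy group is $SO(n)$, it says that the Ricci curvature has positive integral along all geodesics of some fixed length. If the condition fails, the rate function of any weak logarithmic Sobolev inequality grows at least like a universal power of $\log(1/s)$. In particular the logarithmic Sobolev inequality holds over K\"ahler manifolds of positive holomorphic sectional curvature, and fails over all Ricci flat manifolds.
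\end{abstract}

\section{Introduction}

The logarithmic Sobolev inequality expresses the exponential decay of entropy along a symmetric diffusion semigroup, and it keeps its meaning in infinite dimension. Its weak form, introduced by Cattiaux, Gentil and Guillin \cite{CGG}, measures by how much it fails. On the real line both can be decided by a Hardy type criterion. For the Brownian loops of a compact manifold, whose study in this respect began with Gross \cite{Gro}, no such criterion has been available. The purpose of this paper is to give one.

We first fix the setting. Throughout, $M$ is a compact, connected and simply connected Riemannian manifold without boundary, of dimension $n\ge2$, and $p_t$ is the heat kernel of $\frac12\Delta$. For $o\in M$ and $T>0$, let $\mu=\mu_{o,T}$ be the law of the Brownian bridge $(\gamma_s)_{0\le s\le T}$ from $o$ to $o$. Choose an orthonormal frame $u_0:\R^n\to T_oM$, and let $U_s$ be its stochastic parallel transport along $\gamma$ for the Levi-Civita connection. The gradient of a smooth cylinder function $F=f(\gamma_{s_1},\dots,\gamma_{s_l})$, $0<s_i<T$, is the element $DF$ of $H^1_0([0,T],\R^n)$ such that
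$$
\int_0^T\Big\la \frac{d}{ds}DF,\dot h\Big\ra\,ds=\sum_i\la\nabla_if,U_{s_i}h_{s_i}\ra,\qquad h\in H^1_0([0,T],\R^n).
$$
The form $\cE(F)=\int|DF|^2d\mu$ is closable \cite{Dr94}. Its closure is the Ornstein--Uhlenbeck Dirichlet form of the loop space.

\begin{defi}
The measure $\mu$ satisfies a weak logarithmic Sobolev inequality, {\bf WLSI}, with the non-increasing function $\beta:(0,\infty)\to\R^+$, if for all $s>0$ and all bounded $F$ in the domain of $\cE$,
\begin{equation}\tag{{\bf WLSI}}
\Ent(F^2):=\int F^2\log\frac{F^2}{\mu(F^2)}\,d\mu\le\beta(s)\,\cE(F)+s\,{\bf Osc}^2(F).
\end{equation}
It satisfies the logarithmic Sobolev inequality, {\bf LSI}, if $\beta$ can be taken constant.
\end{defi}

When the end point of the path is free, {\bf LSI} holds over every compact manifold \cite{AE,Hs97,CHL}. For loops, Gross \cite{Gro} (on groups, with an invariant gradient) and Gong and Ma \cite{GM} obtained inequalities with an additional unbounded potential. Aida \cite{Ai98} proved that $\cE$ is irreducible when $M$ is simply connected. Topology does not settle the matter, however: Eberle \cite{Ebe} found metrics on spheres for which even the Poincar\'e inequality fails. Chen, Li and Wu used weak logarithmic Sobolev inequalities to prove a spectral gap over hyperbolic space \cite{CLW1}, and they obtained a weak Poincar\'e inequality with rate $s^{-\alpha}$, for every $\alpha>0$, in positive Ricci curvature \cite{CLW2}. We refer to \cite{Dr04,Ai15} for accounts of the problem left open by these works.

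Our criterion is stated on the holonomy bundle $\cP$, the set of frames obtained from $u_0$ by parallel transport along piecewise smooth curves. Since $M$ is simply connected, its holonomy group $H\subset SO(n)$ is compact and connected, and $\cP$ is a compact principal $H$-bundle. For $a\in\R^n$, let $\cH_a$ be the horizontal vector field on $\cP$ which projects to $ua$ at the frame $u$. Its flow $\Phi^a_t$ transports $u$ along the geodesic with initial velocity $ua$. We write $\cR_u$ for the curvature tensor $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ read in the frame $u$, and
$$
J_\xi(u):h\longmapsto\cR_u(h,\xi)\xi
$$
for the Jacobi operator. It is symmetric, and its trace is $\Ric(u\xi,u\xi)$.

\begin{defi}
We say that $M$ has averaged positive curvature, {\bf APC}, if for every unit vector $\xi\in\R^n$ there are a nonnegative symmetric matrix $P$ and a length $L>0$ such that
\begin{equation}\tag{{\bf APC}}
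\forall u\in\cP,\qquad\int_0^L\tr\big(P\,J_\xi(\Phi^\xi_tu)\big)\,dt>0.
\end{equation}
\end{defi}

This property depends neither on $o$ nor on $u_0$, and it is unchanged when the metric is multiplied by a constant. We shall prove that it is equivalent to {\bf LSI}, and that without it $\beta$ must grow at least like a fixed power of $\log(1/s)$. The obstruction is more general than the one in \cite{Ebe}, where loops are trapped near a closed geodesic in a region of negative curvature. Here the relevant curves may have many conjugate points. They need not even be geodesics: they make occasional detours which rotate the parallel frame, and this is how holonomy enters the answer.

Section~\ref{s2} contains the characterization, its consequences and examples. Necessity is proved in Section~\ref{s3} and sufficiency in Section~\ref{s4}; these two sections are independent. Several ideas come from earlier work. Test functions supported near long loops appear in \cite{Gro,Ebe}, and approximation by geodesic polygons in \cite{AD}. The expression of entropy through a drift is F\"ollmer's \cite{Fol}. Martingale representations were used for {\bf LSI} in \cite{CHL}, and in combination with Hardy's inequality for bridges in \cite{GM,Ai00}. The use of the second variation is modelled on the theorems of Myers and Ambrose \cite{Amb}.

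\section{Logarithmic Sobolev inequalities on loop spaces}\label{s2}

\subsection{Characterization via a curvature condition}

\begin{thm}\label{main}
There is a universal constant $\delta>0$ such that, for every compact simply connected Riemannian manifold $M$, the following are equivalent:
\begin{enumerate}
\item[(i)] $M$ satisfies {\bf APC};
\item[(ii)] $\mu_{o,T}$ satisfies {\bf LSI} for all $o\in M$ and $T>0$;
\item[(iii)] $\mu_{o,T}$ satisfies {\bf LSI} for some $o$ and $T$;
\item[(iv)] for some $o$ and $T$, $\mu_{o,T}$ satisfies a {\bf WLSI} with $\displaystyle\liminf_{s\to0}\beta(s)/\log^\delta(1/s)=0$.
\end{enumerate}
\end{thm}

\begin{pf}
Dividing the metric by $T$ reduces us to $T=1$ and multiplies $\cE$ by a constant. The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are trivial, and (iv)$\Rightarrow$(i) follows from Theorem~\ref{nec} below.

Assume (i). Theorem~\ref{suf} below gives $\Ent(F^2)\le C(\cE(F)+\mu(F^2))$. If $\mu(F^2)=1$ and $\cE(F)\le1$, Jensen's inequality yields $-2\log\mu(|F|)\le\Ent(F^2)\le2C$. By homogeneity,
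$$
\mu(F^2)\le\cE(F)+e^{2C}\mu(|F|)^2
$$
for all $F$ in the domain. For a conservative irreducible symmetric Dirichlet form, such a defective Poincar\'e inequality implies $\Var(F)\le C'\cE(F)$. This is \cite[Corollary~1.2]{Wan}, which builds on \cite{Mic}. Our form is irreducible, that is, $\cE(F)=0$ only for constant $F$, by Aida's theorem \cite{Ai98} (see also \cite[Section~1]{CLW2}). Rothaus' inequality $\Ent(F^2)\le\Ent((F-\mu(F))^2)+2\Var(F)$ \cite{Rot} now gives (ii).
\end{pf}

\begin{rem}
Thus {\bf APC} is exactly the condition under which the Ornstein--Uhlenbeck semigroup satisfies $\Ent(\mathbf P_th)\le e^{-ct}\Ent(h)$ for some $c>0$ and all densities $h$. The proof gives no explicit value of $c$, and we do not try to optimize $\delta$. When {\bf APC} fails, we make no claim about the Poincar\'e inequality.
\end{rem}

\subsection{Link with the Ricci and scalar curvatures}

In this subsection geodesics have unit speed.

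\begin{cor}\label{ricci}
The following two conditions are equivalent, and they imply {\bf LSI}:
\begin{enumerate}
\item[(a)] there is $L>0$ such that $\int_0^L\Ric(\dot c,\dot c)\,dt>0$ for every geodesic $c$;
\item[(b)] $\int_0^L\Ric(\dot c,\dot c)\,dt\to+\infty$ as $L\to\infty$, for every geodesic $c$.
\end{enumerate}
If the holonomy group is $SO(n)$, they are also necessary for {\bf LSI}.
\end{cor}

\begin{pf}
By compactness the integrals in (a) have a positive minimum, which gives (b). Under (b), compactness provides $t_0$ such that along each geodesic the integral exceeds $1$ at some time $t\le t_0$. Concatenating, the integral over $[0,L]$ is at least $L/t_0-C$, whence (a). Condition (a) is {\bf APC} with $P=\Id$.

Conversely, let $H=SO(n)$ and let $P,L$ be given by {\bf APC} for some $\xi$. Since $J_\xi\xi=0$, only the compression of $P$ to $\xi^\perp$ matters. If $g\in H$ fixes $\xi$, then $J_\xi(\Phi_t^\xi(ug))=g^{-1}J_\xi(\Phi^\xi_tu)g$, so $gPg^{-1}$ is also admissible. Averaging over $g\in SO(n-1)$ makes the compression a multiple of the identity. As $u\xi$ ranges over all unit tangent vectors, (a) follows.
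\end{pf}

Condition (b) is the hypothesis of Ambrose's compactness theorem \cite{Amb}, imposed at every point. The next obstruction holds whatever the holonomy.

\begin{cor}\label{scal}
If $\mu$ satisfies {\bf LSI}, then $\int_M\mathrm{Scal}\,d\mathrm{vol}>0$.
\end{cor}

\begin{pf}
The flows $\Phi^\xi$ preserve the probability measure on $\cP$ built from the Riemannian volume and the Haar measure. Let $\bar\cR$ and $\bar J_\xi$ be the corresponding means of $\cR_u$ and $J_\xi(u)$. By {\bf APC}, $\bar J_\xi$ has a positive eigenvalue for every $\xi\ne0$.

Split $\R^n$ orthogonally into irreducible $H$-modules $E_i$. The tensor $\bar\cR$ is $H$-invariant and takes values in the Lie algebra $\mathfrak h$ of $H$. Its pair symmetry gives $\bar\cR(E_i,E_j)=0$ for $i\neq j$. Following Cartan, we make $\mathfrak h\oplus\R^n$ a Lie algebra by $[A,X]=AX$ and $[X,Y]=-\bar\cR(X,Y)$. Its Killing form $\mathcal B$ is negative definite on $\mathfrak h$, and equals $c_i\la\cdot,\cdot\ra$ on $E_i$. For $X,\xi\in E_i$,
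$$
\mathcal B([X,\xi],[X,\xi])=c_i\la\bar J_\xi X,X\ra .
$$
If $c_i\geq0$, it follows that $\bar J_\xi\le0$ for $\xi\in E_i$, which is excluded. Hence $c_i<0$, and $\bar J_\xi$ is nonnegative and nonzero for $0\ne\xi\in E_i$. Summing $\tr\bar J_\xi$ over an adapted orthonormal basis shows that the mean scalar curvature is positive.
\end{pf}

\begin{ex}
\begin{itemize}
\item {\bf LSI} fails over every compact simply connected Ricci flat manifold, for instance a K3 surface with a Calabi--Yau metric.
\item {\bf LSI} holds if $M$ is K\"ahler with positive holomorphic sectional curvature. Indeed the complex structure is a constant matrix $\mathsf i$ in the frames of $\cP$, and one takes for $P$ the projection on $\mathsf i\xi$. This covers Hitchin's metrics on all Hirzebruch surfaces \cite{Hit}, although those of index at least $2$ carry no K\"ahler metric of positive Ricci curvature.
\item Let $H=SO(n)$. One closed geodesic with $\int\Ric(\dot c,\dot c)\le0$ rules out {\bf LSI} at every base point, whether or not this geodesic is stable. If $\Ric\ge0$, then {\bf LSI} holds if and only if $\Ric(\dot c,\dot c)$ vanishes identically along no complete geodesic.
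\item Condition (a) is open in the $C^2$ topology. It holds for a metric on $S^2$ whose curvature is positive outside a small flat disc. By perturbation, {\bf LSI} holds for some metrics on $S^2$ whose curvature changes sign.
\end{itemize}
\end{ex}

From now on $T=1$. The letters $c,C$ and the symbol $\cO$ involve positive constants depending only on $M$ and $o$. Matrices carry the Hilbert--Schmidt norm, and ${}^*$ denotes transposition.

\section{A lower bound in weak logarithmic Sobolev inequalities}\label{s3}

\begin{thm}\label{nec}
There is a universal $\delta>0$ with the following property. If {\bf APC} fails and $\mu$ satisfies a {\bf WLSI} with function $\beta$, then $\beta(s)\ge c\log^\delta(1/s)$ for all small $s$.
\end{thm}

We shall build functions supported near a loop of length about $k$, whose entropy is at least $ck^2$ and whose energy is much smaller than $k^2$.

\subsection{Reduction to geodesic polygons}

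Let $p^\nabla_t$ be the heat kernel of half the connection Laplacian on $TM$, and put $\mathsf e_t=(2\pi t)^{-n/2}e^{-d^2/2t}$. We use the following short time asymptotics, see \cite{Lud}. On a fixed neighbourhood of the diagonal, in $C^1$ norm and for $t\le1$,
\begin{equation}\label{heat}
p_t/\mathsf e_t=\vartheta+\cO(t),\qquad p^\nabla_t/\mathsf e_t=\vartheta\,\mathrm{par}+\cO(t).
\end{equation}
Here $\mathrm{par}$ is parallel transport along the minimizing geodesic, and $\vartheta=1+\cO(d^2)$ is smooth and positive.

Let $N$ be a large integer. The law of $z=(\gamma_{1/N},\dots,\gamma_{(N-1)/N})$ has density
$$
\tau(z)=p_1(o,o)^{-1}\prod_{i=0}^{N-1}p_{1/N}(z_i,z_{i+1}),\qquad z_0=z_N=o.
$$
Suppose that all pairs $(z_i,z_{i+1})$ lie in the above neighbourhood. Let $V_i$ be the frame at $z_i$ obtained by transporting $u_0$ along the geodesic polygon, and set
$$
S_lf=\sum_{i=1}^lV_i^{-1}\nabla_if,\qquad 0\le l\le N-1.
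$$

\begin{lem}\label{poly}
If $f$ is smooth and supported on such configurations, and $F=f(z)$, then
$$
\cE(F)\le C\int\min_{y\in\R^n}\frac1N\sum_{l=0}^{N-1}|S_lf-y|^2\,\tau\,dz .
$$
\end{lem}

\begin{pf}
Condition on $z$. Write $U_{i/N}=V_iW_i$ and $W_{i+1}=\Xi_iW_i$. The orthogonal matrices $\Xi_i$ compare stochastic and geodesic transport on the successive bridges, so they are independent. By the covariant Feynman--Kac formula, $p^\nabla_t/p_t$ is the mean of the inverse transport along a bridge. Hence \eqref{heat} gives $\E\,\Xi_i=\Id+\cO(1/N)$, and then $\E|\Xi_i-\Id|^2=2\tr(\Id-\E\,\Xi_i)\le C/N$.

Put $Y_l=S_lf-y$. Summation by parts gives
$$
\sum_{i=1}^lU_{i/N}^{-1}\nabla_if+Y_0=W_l^*Y_l-\sum_{i<l}W_i^*(\Xi_i^*-\Id)Y_i .
$$
Splitting the last sum into a martingale and its compensator, we bound its second moment by $CN^{-1}\sum_i|Y_i|^2$. Finally $|DF|^2$ is the variance of $\sum_{i\le l}U_{i/N}^{-1}\nabla_if$ for $l$ uniform in $\{0,\dots,N-1\}$, and so is at most the mean square over $l$ of the left hand side.
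\end{pf}

We also need the holonomy of a thin quadrilateral. For $u\in\cP$ and small $a,x,x'\in\R^n$, transport the frame $\Phi_1^xu$ along the minimizing geodesic to the base point of $\Phi_1^{x'}\Phi_1^au$. The result has the form $(\Phi_1^{x'}\Phi^a_1u)\Gamma$ with $\Gamma$ orthogonal.

\begin{lem}\label{quad}
With $r=|x|+|x'|$,
$$
\Gamma=\Id+\cR_u\Big(a,\frac{x+x'}2\Big)+\cO\big(r|a|^2+r^2|a|+r|x'-x|\big).
$$
\end{lem}

\begin{pf}
Put $y=x'-x$. The matrix $\Gamma$ is a smooth function of $(u,a,x,y)$. To second order, holonomy is the curvature applied to the area bivector. Thus the Taylor polynomial of degree two of $\Gamma$ is $\Id+\cR_u(a+\frac y2,x+\frac y2)$. The remainder vanishes to third order at the origin. It vanishes identically on $\{x=y=0\}$ and on $\{a=y=0\}$, where the quadrilateral degenerates. It is therefore $\cO(|a||x|(|a|+|x|))$ when $y=0$, and it changes by $\cO(|y|(|a|+r)^2)$ when $y$ is restored. Since $|y|\le r$, the lemma follows.
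\end{pf}

\subsection{Construction of the test functions}

Assume that {\bf APC} fails at the unit vector $\xi$.

\begin{lem}\label{loop}
There is an integer $D_0$ such that the following holds for every integer $L\ge1$, with $\Pi=L(L+2D_0)$. There exist a symmetric matrix $\bar J\le0$ with $|\bar J|\le C$, and a $\Pi$-periodic function $\alpha:\R\to\R^n$, constant on each $[j,j+1)$, $j\in\mathbb Z$, such that:
\begin{enumerate}
\item $|\alpha|\le1$, and $\alpha=\xi$ except during a proportion at most $2D_0/L$ of the time;
\item the solution of $\dot u=\cH_{\alpha(t)}(u)$, $u(0)=u_0$, is $\Pi$-periodic;
\item the mean $\bar\Omega$ over a period of the linear maps $\cR_{u(t)}(\alpha(t),\cdot):\R^n\to\mathfrak{so}(n)$ satisfies $\bar\Omega(x)\xi=-\bar Jx+\cO(|x|/L)$.
\end{enumerate}
\end{lem}

\begin{pf}
Call a step any map $\Phi^a_1$ with $|a|\le1$. By the orbit theorem \cite{Sus}, the orbits of the group generated by the steps are immersed submanifolds tangent to all the $\cH_a$. Horizontal curves therefore stay in an orbit, and the group acts transitively on $\cP$. The frames reached from $u_0$ in $j$ steps form a compact set. By Baire's theorem one of these sets has interior points, and finitely many of its translates cover $\cP$. So there is $D_0$ such that every frame is reached from $u_0$ in $D_0$ steps.

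The convex hull of the matrices $L^{-1}\int_0^LJ_\xi(\Phi_t^\xi u)dt$, $u\in\cP$, is compact. If it missed the cone of nonpositive matrices, a separating linear form would provide a matrix $P$ as in {\bf APC}. Hence it contains some $\bar J\le0$. By Carath\'eodory's theorem, after rounding the weights to multiples of $1/L$, there are frames $u^1,\dots,u^L$ such that
$$
\frac1{L^2}\sum_{j=1}^L\int_0^LJ_\xi(\Phi^\xi_tu^j)\,dt=\bar J+\cO(1/L).
$$
For each $j$ in turn, go from $u_0$ to $u^j$ in $D_0$ steps, follow $\Phi^\xi$ for time $L$, and return to $u_0$ in $D_0$ steps. This defines one period of $\alpha$. The third property follows from $\cR_u(\xi,x)\xi=-J_\xi(u)x$.
\end{pf}

Let $L$ be large and put $\kappa=\Pi^{p_1}$, where $p_1\ge1$ is a numerical integer to be chosen at the end. We run along this loop for a time $k$, which is a multiple of $\Pi$, and sample it at $N$ points, where
$$
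k=\kappa^{15},\qquad N=\kappa^{22}.
$$
Set $u_i=u(i\kappa^{-7})$, $\alpha_i=\alpha(i\kappa^{-7})$ and $\Omega_i=\cR_{u_i}(\alpha_i,\cdot)$ for all $i\ge0$. Then $u_{i+1}=\Phi_1^{\kappa^{-7}\alpha_i}u_i$ and $u_N=u_0$. Let
$$
\Lambda=(L^{-1}\Id-\bar J)^{1/2},
$$
and let $(e_j)$ be an orthonormal basis with $\Lambda e_j=\lambda_je_j$, so that $L^{-1/2}\le\lambda_j\le C$. Given independent standard Gaussian vectors $g_i=\sum_jg_i^je_j$, $1\le i\le N-1$, define
\begin{equation}\label{chain}
x_0=0,\qquad x_{i}=Qx_{i-1}+\kappa^{-14}g_{i}\quad(1\le i\le N-1),\qquad Q=\Id-\kappa^{-10}\Lambda ,
\end{equation}
and put $x_N=g_N=0$. Our random polygon has vertices $z_i=\exp(u_ix_i)$.

Let $\chi=\prod_i\chi_0(\kappa^8x_i)$, where $\chi_0:\R^n\to[0,1]$ is smooth, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Near the support of $\chi$ the $x_i$ are coordinates for $z$. Let $\sigma(z)$ be the Gaussian density of $(x_i)$, expressed there with respect to the Riemannian volume. The test function is
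\begin{equation}\label{test}
F=f(\gamma_{1/N},\dots,\gamma_{(N-1)/N}),\qquad f=\chi\sqrt{\sigma/\tau}.
\end{equation}

\subsection{Estimate of the energy}

\begin{prop}\label{energy}
If the numerical integer $p_1$ is large enough, then $\cE(F)\le Ck^2/L$ for all large $L$.
\end{prop}

\begin{pf}
Expectations refer to the $g_i$. We write $X=\tO(\kappa^\theta)$ if $\|X\|_{L^p}\le C_pL^{p_0}\kappa^\theta$ for all $p<\infty$, uniformly in the indices. The exponent $p_0$ is a numerical integer, independent of $M$, $p$ and $p_1$; it increases finitely many times during the proof. The covariance of $x_i$ is at most $L^{1/2}\kappa^{-18}\Id$, so
$$
x_i=\tO(\kappa^{-9}),\qquad x_{i+1}-x_i=\kappa^{-14}g_{i+1}+\tO(\kappa^{-19})\quad(i\le N-2).
$$
Moreover the event $\{\max_i|x_i|>\kappa^{-8}/2\}$ has probability at most $CNe^{-c\kappa}$. We shall use repeatedly that a sum of at most $N$ terms $\tO(\kappa^\theta)$ is $\tO(\kappa^{\theta+22})$, and is $\tO(\kappa^{\theta+11})$ if the terms are martingale differences.

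\smallskip
\emph{Step 1: the frames.} Write $V_i=(\Phi_1^{x_i}u_i)O_i$. Then $O_0=\Id$ and $O_{i+1}=\Gamma_iO_i$, with $\Gamma_i$ as in Lemma~\ref{quad}. The differential of $x\mapsto\exp(ux)$ is $(\Phi_1^xu)(\Id+\Upsilon(u,x))^{-1}$, where $\Upsilon$ is smooth and vanishes to second order at $x=0$. Consequently
$$
V_i^{-1}\nabla_i=T_i^*\partial_{x_i},\qquad T_i=(\Id+\Upsilon(u_i,x_i))O_i=O_i+\tO(\kappa^{-18}).
$$
When an argument $x_i$ or $x_{i+1}$ has norm larger than $\kappa^{-8}$, we set $\Gamma_i=\Id$, and likewise $\Upsilon=0$. This keeps $O_i$ and $T_i$ adapted, changes nothing on the support of $\chi$, and does not affect $\tO$ estimates. Lemma~\ref{quad} gives, for $i\le N-2$,
\begin{equation}\label{incr}
O_{i+1}-O_i=\Big(\kappa^{-7}\Omega_i(x_i)+\tfrac12\kappa^{-21}\Omega_i(g_{i+1})\Big)O_i+\tO(\kappa^{-23}).
\end{equation}
The increments of $\Upsilon(u_i,x_i)$ are $\tO(\kappa^{-23})$, so $T_{i+1}-T_i$ has the same expansion.

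\smallskip
\emph{Step 2: the derivative of $\log\tau$.} Put $\Delta_i=V_i^{-1}\exp_{z_i}^{-1}(z_{i+1})$. On the support of $\chi$,
$$
\Delta_i=\kappa^{-7}O_i^*\alpha_i+\cO(|x_i|+|x_{i+1}|).
$$
By the first variation formula, $S_l$ applied to $-\frac N2\sum_id(z_i,z_{i+1})^2$ equals $N(\Delta_l-\Delta_0)$.

Consider next the terms $\log(p_{1/N}/\mathsf e_{1/N})(z_i,z_{i+1})$. The edges $i=0$ and $i=l$ contribute $\cO(1)$. For $0<i<l$, the operator $S_l$ moves both ends of the edge by parallel vectors. This is a derivative along a vector field tangent to the diagonal of $M\times M$, and $\log\vartheta$ vanishes there to second order. By \eqref{heat}, such an edge contributes $\cO(|\Delta_i|^2+1/N)=\cO(\kappa^{-14})$. Therefore, on the support of $\chi$,
\begin{equation}\label{Stau}
k^{-1}S_l\log\tau=O_l^*\alpha_l-\alpha_0+\tO(\kappa^{-2}).
\end{equation}

\smallskip
\emph{Step 3: the derivative of $\log\sigma$.} The Jacobian of the exponential map has logarithmic derivative $\cO(|x|)$. Hence $\partial_{x_i}\log\sigma=\kappa^{14}(Qg_{i+1}-g_i)+\cO(|x_i|)$. Summing by parts,
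$$
S_l\log\sigma=-\kappa^{14}\sum_{i<l}(T_{i+1}-T_i)^*g_{i+1}-\kappa^4\sum_{i<l}O_i^*\Lambda g_{i+1}+\tO(\kappa^{14}).
$$
Insert \eqref{incr}, remembering that $\Omega_i$ takes skew-symmetric values. The terms $\kappa^7O_i^*\Omega_i(x_i)g_{i+1}$ are martingale differences, with sum $\tO(\kappa^9)$. The terms $\frac12\kappa^{-7}O_i^*\Omega_i(g_{i+1})g_{i+1}$ can be replaced by their conditional means, at a total cost $\tO(\kappa^4)$. The remainders add up to $\tO(\kappa^{13})$. We obtain
\begin{equation}\label{Ssig}
k^{-1}S_l\log\sigma=\frac1{2N}\sum_{i<l}\sum_jO_i^*\Omega_i(e_j)e_j-\frac1{\sqrt N}\sum_{i<l}O_i^*\Lambda g_{i+1}+\tO(\kappa^{-1}).
\end{equation}

\smallskip
\emph{Step 4: averaging.} Define the skew-symmetric matrices $A_j=\bar\Omega(e_j)/\lambda_j$. We claim that
\begin{align}
\frac1N\sum_{i<l}\sum_jO_i^*\Omega_i(e_j)e_j&=\frac1N\sum_{i<l}\sum_jO_i^*A_j\lambda_je_j+\tO(\kappa^{-2}),\label{av1}\\
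O_l^*-\Id&=\frac1{2N}\sum_{i<l}\sum_jO_i^*A_j^2-\frac1{\sqrt N}\sum_{i<l}\sum_jO_i^*A_jg^j_{i+1}+\tO(\kappa^{-1}).\label{av2}
\end{align}
The second formula says that $O_i$ is close to a Brownian motion on the rotation group.

Cut the indices into blocks of length $\kappa^{14}$. Within a block, $O_i$ varies by $\tO(\kappa^{-2})$ because of \eqref{incr}. The sequence $\Omega_i$ has period $\Pi\kappa^7$, so its average over a block is $\bar\Omega+\tO(\kappa^{-7})$. An incomplete block has weight at most $\kappa^{-8}$. This proves \eqref{av1}.

For \eqref{av2}, we first sum \eqref{incr}. The terms containing $g_{i+1}$ form a martingale of size $\tO(\kappa^{-10})$, so
$$
O_l^*-\Id=-\kappa^{-7}\sum_{i<l}O_i^*\Omega_i(x_i)+\tO(\kappa^{-1}).
$$
Introduce the deterministic linear maps $G_i(x)=\kappa^{-7}\sum_{r\ge0}\Omega_{i+r}(Q^rx)$. The partial sums of $\kappa^{-7}(\Omega_i-\bar\Omega)$ are $\cO(\Pi)$, and the eigenvalues of $Q$ lie in $(0,1)$. Abel summation thus gives $G_i(e_j)=\kappa^3A_j+\cO(\Pi)$. In particular $G_i(x_i)=\tO(\kappa^{-6})$. By \eqref{chain},
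$$
\kappa^{-7}\Omega_i(x_i)=G_i(x_i)-G_{i+1}(x_{i+1})+\kappa^{-14}G_{i+1}(g_{i+1}).
$$
Another summation by parts yields
$$
O_l^*-\Id=-\sum_{i<l}(O_{i+1}-O_i)^*G_{i+1}(x_{i+1})-\kappa^{-14}\sum_{i<l}O_i^*G_{i+1}(g_{i+1})+\tO(\kappa^{-1}).
$$
The second term differs from the martingale in \eqref{av2} by a martingale of size $\tO(\kappa^{-3})$. In the first term we use
$$
-(O_{i+1}-O_i)^*=\kappa^{-7}O_i^*\Omega_i(x_i)+\tO(\kappa^{-21}),\qquad G_{i+1}(x_{i+1})=\kappa^3\bar\Omega(\Lambda^{-1}x_i)+\tO(\kappa^{-9}).
$$
With $y_i=\kappa^9x_i$, this term becomes
$$
\frac1N\sum_{i<l}O_i^*\,\Omega_i(y_i)\,\bar\Omega(\Lambda^{-1}y_i)+\tO(\kappa^{-3}).
$$
The $y_i$ are centred and jointly Gaussian. With $\theta=\kappa^{-10}L^{-1/2}$, they satisfy
$$
|\E\,y_iy_{i'}^*|\le CL^{1/2}e^{-\theta|i-i'|},\qquad \E\,y_iy_i^*=\tfrac12\Lambda^{-1}+\cO(\kappa^{-10}+L^{1/2}e^{-\theta i}).
$$
By Wick's formula and the equivalence of moments of Gaussian quadratic forms, the average of $\Omega_i(y_i)\bar\Omega(\Lambda^{-1}y_i)$ over a block is $\frac12\sum_jA_j^2+\tO(\kappa^{-2})$. Freezing $O_i$ on each block as before proves \eqref{av2}.

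\smallskip
\emph{Step 5: cancellation.} The third property in Lemma~\ref{loop} and the definition of $\Lambda$ give
$$
\lambda_je_j-A_j\xi=\lambda_j^{-1}\big(\Lambda^2e_j+\bar Je_j+\cO(1/L)\big)=\cO(L^{-1/2}).
$$
Since the $A_j$ can be large, we correct $\xi$ slightly. Let $\xi'$ minimize $|\xi'-\xi|^2+\sum_j|\lambda_je_j-A_j\xi'|^2$, and put $\epsilon_j=\lambda_je_j-A_j\xi'$. Comparison with $\xi$ and the first order condition give
\begin{equation}\label{ls}
|\xi'-\xi|^2+\sum_j|\epsilon_j|^2\le C/L,\qquad\sum_jA_j\epsilon_j=\xi-\xi'.
\end{equation}
Combine \eqref{Stau}, \eqref{Ssig} and \eqref{av1} with \eqref{av2} applied to the vector $\xi'$. On the support of $\chi$ we find
\begin{multline*}
k^{-1}S_l\log(\sigma/\tau)-(\alpha_0-\xi')\\
=O_l^*(\xi'-\alpha_l)+\frac1{2N}\sum_{i<l}O_i^*\sum_jA_j\epsilon_j-\frac1{\sqrt N}\sum_{i<l}\sum_jO_i^*\epsilon_jg^j_{i+1}+\tO(\kappa^{-1}).
\end{multline*}
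By \eqref{ls} and the first property in Lemma~\ref{loop}, the second moment of the right hand side, averaged over $l$, is at most $C/L+CL^{2p_0}\kappa^{-2}$. We choose $p_1=p_0+1$, so that this is at most $C/L$.

Finally $S_lf=\sqrt{\sigma/\tau}\,(\frac12\chi S_l\log(\sigma/\tau)+S_l\chi)$. The term $S_l\chi$ is bounded by $CN\kappa^8$ and vanishes outside an event of probability $CNe^{-c\kappa}$. It remains to apply Lemma~\ref{poly} with $y=\frac k2f(z)(\alpha_0-\xi')$.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{nec}]
Let $F$ be given by \eqref{test}. For large $L$ we have $\mu(F^2)=\E\chi^2\ge1/2$. On the support of $f$, all the distances $d(z_i,z_{i+1})$ are at most $2k/N$, and at least half of them exceed $k/(2N)$. Since $N\log N=o(k^2)$, \eqref{heat} shows that $e^{-Ck^2}\le\tau\le e^{-ck^2}$ there. Also $\sigma\le(C\kappa^{14})^{nN}$. Changing the constants,
$$
\mu(F\ne0)\le e^{-ck^2},\qquad{\bf Osc}^2(F)\le e^{C_1k^2}.
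$$
By Jensen's inequality, $\Ent(F^2)\ge\mu(F^2)\log(1/\mu(F\neq0))\ge ck^2/2$. Apply {\bf WLSI} with $s_L=e^{-C_1k^2}$. Proposition~\ref{energy} gives $ck^2/2\le C\beta(s_L)k^2/L+1$, so $\beta(s_L)\ge c'L$. Now $\log(1/s_L)$ is of order $L^{60p_1}$ and $\beta$ is non-increasing. The theorem follows with $\delta=1/(60p_1)$.
\end{pf}

\section{Control of the entropy under averaged positive curvature}\label{s4}

\begin{thm}\label{suf}
If {\bf APC} holds, then $\Ent(F^2)\le C(\cE(F)+\mu(F^2))$ for all $F$ in the domain of $\cE$.
\end{thm}

By density, and by replacing $F$ with $\sqrt{F^2+\varepsilon}$, it suffices to treat a positive smooth cylinder function $F=f(\gamma_{s_1},\dots,\gamma_{s_l})$ with $\mu(F^2)=1$. In this section $\E$ and $\|\cdot\|$ denote the expectation and the $L^2$ norm for $\nu=F^2\mu$. Constants do not depend on $F$.

\subsection{The drift}

Let $\W$ be the Wiener measure from $o$. Under $\W$ the anti-development $b=\int U^{-1}\circ d\gamma$ is a Brownian motion, which generates the natural filtration $(\cF_s)$. We write $\Ric_s$ for the Ricci tensor in the frame $U_s$.

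We recall the integration by parts formula on path space \cite{Bis,Dr92,FM}. Fix $S<1$, and let $h$ be adapted on $[0,S]$, with $h_0=0$ and $\dot h$ bounded. Put
$$
q_s=\int_0^s\cR_{U_r}(\circ db_r,h_r),\qquad\hat h=\dot h+\tfrac12\Ric\,h,\qquad b^\varepsilon=\int e^{-\varepsilon q}\,db+\varepsilon\int\hat h\,ds .
$$
Let $\partial_h\Psi$ be the derivative of $\Psi(b^\varepsilon)$ at $\varepsilon=0$. The development of $b^\varepsilon$ is differentiable in every $L^p$, with $\partial_h\gamma_s=U_sh_s$, and the covariant derivative of $U_s$ is $U_sq_s$. Since $q$ is skew-symmetric, the theorems of L\'evy and Girsanov give
\begin{equation}\label{ibp}
\E_\W[\partial_h\Psi]=\E_\W\Big[\Psi\int_0^S\la\hat h,db\ra\Big]
\end{equation}
whenever the derivative exists in $L^2$.

For $s_l<S<1$, the density of $\nu$ with respect to $\W$ on $\cF_S$ is the smooth positive cylinder function $G_S=F^2p_{1-S}(\gamma_S,o)/p_1(o,o)$. By the Markov property and Girsanov's theorem, there is a $\nu$-Brownian motion $w$ such that
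\begin{equation}\label{fol}
db=dw+v\,ds,\qquad\E\log G_S=\frac12\E\int_0^S|v|^2ds .
\end{equation}
The drift $v$ is adapted, right-continuous, independent of $S$, and bounded on each $[0,S]$. Set
$$
\eta_s=\frac d{ds}D\log F^2=\sum_i(\mathbf 1_{s<s_i}-s_i)U_{s_i}^{-1}\nabla_i\log f^2,\qquad\bar\eta_s=\E[\eta_s|\cF_s],\qquad m=v-\bar\eta,
$$
with right-continuous versions. For $0<t\le1/2$, put
$$
\cI=\E\int_0^1|\eta|^2ds=4\cE(F),\qquad\cI(t)=\E\int_{1-t}^{1-t/2}|\eta|^2ds .
$$

\begin{lem}\label{mart}
There is a predictable matrix process $K$, square integrable on each $[0,S]$, such that
\begin{equation}\label{dm}
dm=K\,dw+\tfrac12\Ric\,v\,ds\qquad\text{on }[0,1).
\end{equation}
\end{lem}

\begin{pf}
Apply \eqref{ibp} to $\Psi=G_S$ and to $h$ with $h_S=0$, extended by $0$. It reads $\E\int\la\dot h,\eta\ra=\E\int\la\hat h,v\ra$. Equivalently $\E\int\la\dot h,m'\ra=0$, where $m'_s=m_s-\frac12\int_0^s\Ric\,v\,dr$. Take $r<s<S$ and $\dot h=\varepsilon^{-1}(\mathbf 1_{[r,r+\varepsilon]}-\mathbf 1_{[s,s+\varepsilon]})a$, with $a$ bounded and $\cF_r$-measurable. Letting $\varepsilon\to0$ shows that $m'$ is a martingale, bounded on $[0,S]$. As $\nu$ and $\W$ are equivalent on $\cF_S$, $w$ has the predictable representation property.
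\end{pf}

\subsection{An index inequality}

Let $\varphi:[0,1]\to[0,1]$ be deterministic and Lipschitz, and vanish on $[0,s_0]\cup[S,1]$ for some $0\le s_0<S<1$. Put
$$
\Theta=\int|\dot\varphi|\,\|\eta_s\|\,ds,\qquad B=1+\cI+\Theta^2+\int\dot\varphi^2ds,\qquad \mathsf r^2=\E\int\varphi^2|m|^2ds,\qquad\mathsf k^2=\E\int\varphi^2|K|^2ds .
$$
The next statement replaces the second variation formula, with $m$ in the role of the velocity of a geodesic. It requires no curvature assumption.

\begin{prop}\label{index}
With constants independent of $\varphi$, we have $\mathsf k^2\le C(B+\mathsf r^2)$. Moreover, for every $\cF_{s_0}$-measurable vector $a$ with $|a|\le1$,
$$
\E\int\varphi^2\la J_{m_s}(U_s)a,a\ra\,ds\le C\big(B+\mathsf r\sqrt B\big).
$$
\end{prop}

\begin{pf}
We may assume $S>s_l$. Take $h=\varphi a$, and write $J_a$ for $J_a(U_s)$. Put
$$
A=\dot\varphi\,\Id+\tfrac12\varphi\Ric,\qquad j_a=\int\la Aa,db\ra,\qquad Z=qa .
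$$
Then $\hat h=Aa$ and $dZ=\varphi J_a\circ db=\varphi J_a\,db+\cO(\varphi)ds$. In particular $\|Z_s\|\le C(1+\mathsf r+\sqrt\cI)$.

The perturbation leaves $b$ unchanged on $[0,s_0]$, hence also $a$. We have $\partial_hdb=Aa\,ds-q\,db$ and $\partial_h\Ric=\varphi\nabla_a\Ric+\Ric\,q-q\Ric$. Since $qA+\frac12\varphi(\Ric\,q-q\Ric)=Aq$, it follows that
$$
\partial_hj_a=\int|Aa|^2ds+\int\big\la AZ+\tfrac12\varphi^2(\nabla_a\Ric)a,\,db\big\ra .
$$
Formula \eqref{ibp} for $\Psi=G_Sj_a$ therefore gives
\begin{equation}\label{second}
\E j_a^2=\E\Big[j_a\int\dot\varphi\la a,\eta\ra ds\Big]+\E\int\Big(|Aa|^2+\la AZ,v\ra+\cO(\varphi^2|v|)\Big)ds .
\end{equation}
Next apply It\^o's formula to $\varphi\la Z,m\ra$, which vanishes at times $0$ and $S$. By \eqref{dm},
$$
\E\int\la AZ,v\ra ds=\E\int\Big(\dot\varphi\la Z,\bar\eta\ra-\varphi^2\la J_av,m\ra+\cO\big(\varphi^2(|m|+|K|)\big)\Big)ds .
$$
The stochastic integrals have mean zero, because $m$ and $v$ are bounded on $[0,S]$ and $\sup|Z|$ has all moments. Substitute this in \eqref{second}. The first term on the right of \eqref{second} is at most $\frac12\E j_a^2+\frac12\Theta^2$, and $\E\int\dot\varphi\la Z,\bar\eta\ra\le\Theta\sup_s\|Z_s\|$. Using $v=m+\bar\eta$ and $\la J_am,m\ra=\la J_ma,a\ra$, we get
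\begin{equation}\label{pre}
\tfrac12\E j_a^2+\E\int\varphi^2\la J_ma,a\ra ds\le C\big(B+\mathsf r\sqrt B+\mathsf k\big).
\end{equation}
Finally, $\int d(\varphi m)=0$ and \eqref{dm} show that
$$
\int A\,db=\int(A-\varphi K)\,dw+\int\dot\varphi\,\bar\eta\,ds .
$$
Thus $\mathsf k^2\le C(B+\sum_i\E j_{e_i}^2)$ for an orthonormal basis $(e_i)$. By \eqref{pre}, $\mathsf k^2\le C(B+\mathsf r^2+\mathsf k)$, which proves the first assertion. Inserting it in \eqref{pre} proves the second.
\end{pf}

\begin{prop}\label{mbound}
Under {\bf APC}, we have $\|m_s\|^2\le C(1+\cI)$ for $s\le1/2$, and
\begin{equation}\label{mt}
\|m_{1-t}\|^2\le C\Big(\cI+\frac{1+\cI(t)}t\Big),\qquad0<t\le\tfrac12 .
\end{equation}
\end{prop}

\begin{pf}
\emph{Step 1: reduction to time $1/2$.} Let $X^2=\|m_{1/2}\|^2+1+\cI$. We apply Gronwall's lemma to \eqref{dm}, once backward in time after conditioning and once forward. This gives
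\begin{equation}\label{gron}
\|m_s\|^2\le C(\|m_{s'}\|^2+\cI)\quad(s\le s'),\qquad\|m_s\|^2\le C\Big(X^2+\E\int_{1/2}^s|K|^2dr\Big)\quad(s\ge\tfrac12).
\end{equation}
Let $\varphi_0$ equal $1$ up to time $1-t$, vanish after $1-t/2$, and be affine in between. Take $\varphi(s)=2s$ on $[0,\frac12]$ and $\varphi(s)=e^{-\lambda(s-1/2)}\varphi_0(s)$ on $[\frac12,1]$. For $r\ge\frac12$ we have $\int_r^1\varphi^2\le\varphi(r)^2/(2\lambda)$. Hence \eqref{gron} yields $\mathsf r^2\le C(X^2+\mathsf k^2/\lambda)$. Fix $\lambda$ so large that the last term is absorbed in the bound $\mathsf k^2\le C(B+\mathsf r^2)$. For this $\varphi$ we have $B\le C(\cI+(1+\cI(t))/t)$, and therefore
\begin{equation}\label{fwd}
\sup_{s\le1-t}\|m_s\|^2+\E\int_{1/2}^{1-t}|K|^2ds\le C\Big(X^2+\frac{1+\cI(t)}t\Big).
\end{equation}
It remains to prove that $X^2\le C(1+\cI)$.

\smallskip
\emph{Step 2: a pointwise form of {\bf APC}.} Given a unit vector $\xi$, take $P$ and $L$ from the definition, normalized so that $P\le\Id$. Put
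$$
g(u)=\int_0^L(1-r/L)\tr\big(PJ_\xi(\Phi^\xi_ru)\big)dr .
$$
Then $\tr(PJ_\xi)+\cH_\xi g=L^{-1}\int_0^L\tr(PJ_\xi\circ\Phi^\xi_r)dr$ is positive on $\cP$. With $P$ and $g$ fixed, the left hand side stays positive when $\xi$ moves slightly. By compactness of the sphere, there are $c>0$ and a finite list of pairs $(P,g)$ such that each $\zeta\in\R^n$ satisfies
\begin{equation}\label{cob}
\tr(PJ_\zeta)+|\zeta|\,\cH_\zeta g\ge c|\zeta|^2\qquad\text{on }\cP
\end{equation}
for at least one of them.

\smallskip
\emph{Step 3: freezing the direction.} Divide $[\frac12,\frac34]$ into intervals of a small length $\ell$. By \eqref{fwd} with $t=\frac14$, one of them, say $[s_0,s_0+\ell]$, satisfies $\E\int_{s_0}^{s_0+\ell}|K|^2\le C\ell X^2$. Put $\zeta=m_{s_0}$. By \eqref{dm} and \eqref{fwd}, $\|m_s-\zeta\|\le C\sqrt\ell\,X$ on this interval.

Let $(P,g)$ be the first pair of the list for which \eqref{cob} holds; it is $\cF_{s_0}$-measurable. Let $\varphi(s)=\sin(\pi(s-s_0)/\ell)$ on the interval and $\varphi=0$ elsewhere. Evaluate \eqref{cob} at $U_s$, integrate against $\varphi^2$, and replace $\zeta$ by $m_s$ in $J_\zeta$ and $\cH_\zeta$. We obtain
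$$
\frac{c\ell}2\|\zeta\|^2\le\E\int\varphi^2\tr(PJ_{m})\,ds+\E\Big[|\zeta|\int\varphi^2\,\cH_{m}g(U_s)\,ds\Big]+C\ell^{3/2}X^2 .
$$
Here $B\le C_\ell(1+\cI)$ and $\mathsf r\le CX$. Proposition~\ref{index}, applied to the vectors $P^{1/2}e_i$, bounds the first term by $C_\ell X\sqrt{1+\cI}$.

The drift of $g(U_s)$ is $\cH_vg+\cO(1)$. It\^o's formula for $|\zeta|\varphi^2g(U_s)$ thus gives $\E[|\zeta|\int\varphi^2\cH_vg\,ds]\le C\|\zeta\|$. As $m=v-\bar\eta$, the second term is at most $CX\sqrt{1+\cI}$.

By \eqref{gron}, $X^2\le C(\|\zeta\|^2+1+\cI)$. Altogether $X^2\le C\sqrt\ell\,X^2+C_\ell X\sqrt{1+\cI}$, where $C$ does not depend on $\ell$. Choosing $\ell$ small ends the proof.
\end{pf}

\subsection{Behaviour near the end point}

By itself \eqref{mt} leaves a logarithmic divergence in \eqref{fol}. We remove it by comparing $v$ with the drift of a Euclidean bridge. Fix a smooth function $\rho\ge d(\cdot,o)^2$ on $M$, equal to $d(\cdot,o)^2$ near $o$. Then
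\begin{equation}\label{rho}
|\nabla\rho|^2+|\nabla^2\rho-2\Id|\le C\rho,\qquad\big||\nabla\rho|^2-4\rho\big|\le C\rho^2 .
\end{equation}
Write $\rho_s=\rho(\gamma_s)$ and $Y_s=-\frac12U_s^{-1}\nabla\rho(\gamma_s)$.

We use Hardy's inequality in the following form. Let $\theta\in L^2(ds\,d\nu)$ be adapted. Suppose that $Z_s-\int_0^s\theta_rdr$ is a martingale on $[0,1)$ and that $Z_s\to0$ in $L^1$ as $s\to1$. Then $Z_s=-\E[\int_s^1\theta_rdr|\cF_s]$, and so
\begin{equation}\label{hardy}
\E\int_0^1\frac{|Z_s|^2}{(1-s)^2}\,ds\le4\,\E\int_0^1|\theta_s|^2ds .
\end{equation}

\begin{lem}\label{endpt}
Under {\bf APC},
$$
\E\int_0^1\Big(\frac{\rho_s^2}{(1-s)^2}+\Big|v_s-\frac{Y_s}{1-s}\Big|^2\Big)ds\le C(1+\cI).
$$
\end{lem}

\begin{pf}
Fix $t\le\frac12$ and put $s=1-t$. We apply \eqref{mt} to the positive cylinder function $\tilde F=F\sqrt{\rho_s+t}$, suitably normalized. Let $\zeta=U_s^{-1}\nabla\rho(\gamma_s)/(\rho_s+t)$, so that $(\rho_s+t)|\zeta|^2\le C$ and $\tilde\eta_r=\eta_r+(\mathbf 1_{r<s}-s)\zeta$. The new factor is $\cF_s$-measurable. It therefore changes neither the drift nor the conditional expectations from time $s$ on, and $\tilde m_s=m_s+s\zeta$. Multiplying \eqref{mt} for $\tilde F$ by the normalizing constant $\E(\rho_s+t)$, we get
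$$
\E\big[\rho_{1-t}|m_{1-t}|^2\big]\le C\Big(1+\cI+\frac{\E\rho_{1-t}+\cI(t)}t\Big).
$$
Now $\int_0^{1/2}\cI(t)\,dt/t\le\cI\log2$. Using Proposition~\ref{mbound} on $[0,\frac12]$ as well, we deduce
\begin{equation}\label{Sig}
\Sigma:=\E\int_0^1\rho_s|v_s|^2ds\le C\Big(1+\cI+\E\int_0^1\frac{\rho_s}{1-s}\,ds\Big).
\end{equation}
This quantity is finite: $F$ is bounded, and $\mu(\rho_s)\le C(1-s)$ by time reversal.

The drift of $\rho_s$ is $-2\la Y,v\ra+\cO(1)$. By \eqref{hardy} and \eqref{rho}, $\E\int\rho_s^2(1-s)^{-2}ds\le C(1+\Sigma)$. Then \eqref{Sig} gives $\Sigma\le C(1+\cI+\sqrt{1+\Sigma})$. Hence $\Sigma\le C(1+\cI)$, which proves the first half of the lemma.

By It\^o's formula and \eqref{rho}, the drift of $Y$ is $-v+\cO(1+\rho_s|v|)$. Consequently the drift of $Z_s=(1-s)m_s-Y_s$ is
$$
\theta=\bar\eta+\cO\big(1+\rho_s|v|+(1-s)|v|\big).
$$
From \eqref{mt} we have $\|m_s\|^2\le C(1+\cI)/(1-s)$. It follows that $Z_s\to0$ in $L^2$ and, with the bound on $\Sigma$, that $\E\int|\theta|^2\le C(1+\cI)$. Since $v-Y/(1-s)=\bar\eta+Z/(1-s)$, the second half follows from \eqref{hardy}.
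\end{pf}

\begin{pf}[Proof of Theorem~\ref{suf}]
Let $\psi_s=-\frac{\rho}{2(1-s)}-\frac n2\log(1-s)$, so that $U_s^{-1}\nabla\psi_s(\gamma_s)=Y_s/(1-s)$. On a compact manifold $p_t\ge c\,t^{-n/2}e^{-d^2/2t}$ for $t\le1$, see \cite[Section~5.3]{Hs02}. Hence $\log p_{1-S}(\cdot,o)\ge\psi_S-C$. By \eqref{fol} and It\^o's formula for $\psi_s(\gamma_s)$,
\begin{align*}
\Ent(F^2)&\le C+\frac12\E\int_0^S|v|^2ds-\E\psi_S(\gamma_S)\\
&=C+\frac12\E\int_0^S\Big|v-\frac Y{1-s}\Big|^2ds-\E\int_0^S\Big(\partial_s\psi+\frac12\Delta\psi+\frac12|\nabla\psi|^2\Big)(\gamma_s)\,ds .
\end{align*}
The last integrand equals
$$
\frac{|\nabla\rho|^2-4\rho}{8(1-s)^2}+\frac{2n-\Delta\rho}{4(1-s)},
$$
whose absolute value is at most $C(1+\rho^2/(1-s)^2)$ by \eqref{rho}. Lemma~\ref{endpt} now gives $\Ent(F^2)\le C(1+\cI)=C(1+4\cE(F))$.
\end{pf}

\end{document}
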